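# Unique continuation for the wave equation: the exact Hölder exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the continuation of a wave from an arbitrary open subset of a space-time domain when neither initial nor boundary values are known. We introduce a function $\alpha$, the upper envelope of those subsolutions of a degenerate elliptic equation that obey a maximum principle on light rays. We prove that, for the wave operator with a generic smooth real potential, the optimal Hölder exponent of the continuation equals $\alpha$ at every point. For the free wave operator, and for smooth potentials that are analytic or independent of time, $\alpha$ is the best exponent that survives small perturbations. No convexity or regularity is assumed of the geometry. For a half ball we compute the exponent of the free equation in the limit of long observation times.

## 1. Introduction

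When a wave is recorded in one part of space-time and has to be inferred in another, an error of size $\delta$ in the record may grow to size $\delta^\theta$, or worse. The exponent $\theta$ changes from point to point. It is the fraction of correct digits that survive the continuation, and it limits the accuracy of every numerical method. Carleman estimates show that it is positive in suitably convex regions, but the value they give depends on the choice of a weight. Here we determine the exponent in every geometry, for the wave operator with a generic smooth potential.

The rest of this section formulates the problem and describes the results. Section 2 proves the stability estimates, and Section 3 constructs solutions showing that they are sharp. Section 4 combines the two halves, computes an example and derives local convergence rates for a finite element method.

### 1.1. Statement of the problem

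Let $d\ge2$ and $n=1+d$. We write $x=(x^0,\dots,x^d)=(t,\mathbf x)\in\mathbb R^n$ and $\Box=\partial_t^2-\Delta$. Let $W\subset Q\subset\mathbb R^n$ be open sets. The equation is posed in $Q$ and the data are given in $W$. We consider the estimate

$$
\|u\|_{L^2(U)}\le C\big(\|u\|_{L^2(W_0)}+\|(\Box+V)u\|_{H^{-1}(Q_0)}\big)^{\theta}\,\|u\|_{L^2(Q_0)}^{1-\theta},\qquad u\in L^2(Q_0), \tag{1}
$$

for open sets with $W_0\Subset W$ and $U\cup W_0\subset Q_0\Subset Q$. It remains true if $U$ or $\theta$ is decreased, or if $W_0$ and $Q_0$ are enlarged.

The *local Hölder exponent* $\alpha_V(x)$ is the supremum of those $\theta\in(0,1)$ for which (1) holds with some $U\ni x$ and some $W_0,Q_0,C$. It is zero if there is no such $\theta$. Our aim is to find this function.

John [15] showed that continuation of waves can be merely logarithmically stable. For time-independent coefficients, logarithmic estimates hold inside the whole region of uniqueness given by Tataru's theorem [19]; see [4, 16], and [9] for the behavior near its edge. Hölder estimates follow from Hörmander's pseudoconvexity condition [13, 14]. Lipschitz estimates follow from the geometric control condition when the boundary values are known [2]. In the other direction, smooth time-dependent potentials can destroy uniqueness [1]. Liao, Lü and Zhang [17] recently showed that this can happen for real potentials and under geometric control.

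Our starting point is the work of Burman, Oksanen, Preuss and Zhao [6]. They prove an estimate of the form (1) for $V=0$ in part of a half ball, with an unspecified exponent, and design a finite element method whose convergence rate is proportional to that exponent. Their experiments suggest the value $1$ for smooth noise and a value below $0.85$ for carefully chosen noise. For the Laplace equation in concentric balls, the sharp exponent and its numerical role are discussed in [5]. We know of no earlier determination of the exponent for waves in a general geometry.

### 1.2. Overview of results

Let $J=\operatorname{diag}(-1,1,\dots,1)$ and $\langle p,q\rangle=p\cdot Jq$. A vector $p\ne0$ is spacelike, null or timelike according as $\langle p,p\rangle$ is positive, zero or negative. We write $\psi'$ and $\psi''$ for the Euclidean gradient and Hessian, and $A[\xi]=A\xi\cdot\xi$. For $p\neq0$ and a symmetric matrix $A$, set

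$$
\mathcal C(p)=\{(\xi,s)\in\mathbb R^n\times\mathbb R:\ |\xi|^2+s^2=1,\ \ p\cdot\xi=0,\ \ \langle\xi,\xi\rangle=s^2\langle p,p\rangle\},
$$

$$
\mathcal H(p,A)=\min_{(\xi,s)\in\mathcal C(p)}\big(A[\xi]+s^2A[Jp]\big),\qquad \min\emptyset=+\infty .
$$

The inequality $\mathcal H(\psi',\psi'')>0$ is Hörmander's condition on a Carleman weight. For spacelike $p$, the inequality $\mathcal H(p,A)\ge0$ says that $A$ has nonnegative trace on each spacelike two-plane containing $Jp$.

**Definition.** An upper semicontinuous function $b:\mathbb R^n\to[0,1]$ with compact support in $Q$ is *admissible* if there is a compact set $E\subset W$ with the following properties.

- **(A1)** On every closed null segment disjoint from $E$, the maximum of $b$ is attained at an endpoint.
- **(A2)** If $\psi$ is smooth, $b-\psi$ has a local maximum at $x\notin E$, and $\psi'(x)$ is spacelike, then $\mathcal H(\psi'(x),\psi''(x))\ge0$.

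We set

$$
\alpha(x)=\sup\{b(x): b\text{ admissible}\}. \tag{2}
$$

This function depends only on $Q$ and $W$. It plays the part that harmonic measure plays for holomorphic functions. We prove the following.

- **The exact exponent** (Theorem 12). For all $V$ in a residual subset of $C^\infty(Q;\mathbb R)$,
$$\alpha_V(x)=\alpha(x)\quad\text{for every }x\in Q.$$
- **Stability** (Theorem 5). Let $V_0$ be analytic, or smooth and independent of time; for instance $V_0=0$. If $\theta<\alpha(x)$, then (1) holds near $x$, uniformly for $V$ close to $V_0$ in $L^\infty$.
- **Sharpness** (Theorem 11). If $\theta>\alpha(x)$, then (1) does not hold uniformly on any nonempty open subset of $C^\infty(Q;\mathbb R)$.
- **The half ball** (Proposition 13). In the geometry of [6], with data outside a half ball of radius $r$, the exponent of the free equation tends to
$$\frac2\pi\arctan\frac{2r|x^1|}{r^2-|\mathbf x|^2}$$
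as the observation time tends to infinity.

Condition (A2) alone does not imply stability. It is blind to a plateau of $b$ bounded by spacelike surfaces, however short its duration. The stability proof therefore has two parts. Carleman estimates and a viscosity comparison show that a failure of (1) must occur on a plateau. On the plateau, energy estimates and (A1) give a contradiction.

We do not decide the endpoint $\theta=\alpha(x)$. For special potentials $\alpha_V$ can exceed $\alpha$; see Remark 2.

## 2. Stability results

We write $S^r=\{x:\operatorname{dist}(x,S)<r\}$. The following properties of $\mathcal H$ will be used throughout.

- It is lower semicontinuous on $\{p\neq0\}$ and nondecreasing in $A$. Its sign is unchanged if $p$ or $A$ is multiplied by a positive number.
- If $p$ is timelike, then $\mathcal C(p)$ is empty.
- If $p$ is spacelike, the hyperplane $p\cdot\xi=0$ is Lorentzian of dimension $d\ge2$. Hence the pairs with $s\ne0$ are dense in $\mathcal C(p)$.
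- It is continuous where $p$ is spacelike, because nearby spacelike vectors are related by a dilation and a Lorentz transformation close to the identity.

### 2.1. The decay rate of a sequence of waves

We begin with Hörmander's estimate [13, Section 28.2], shifted in the Sobolev scale as in [6].

**Lemma 1.** *Let $\psi$ be smooth near $y$, with $\psi'(y)\neq0$ and $\mathcal H(\psi'(y),\psi''(y))>0$. Then*
$$\tau^{1/2}\|e^{\tau\psi}w\|_{L^2}\lesssim\|e^{\tau\psi}\Box w\|_{H^{-1}}$$
*for large $\tau$ and all $w\in L^2$ supported in a fixed small neighborhood of $y$.*

*Proof.* Write $P_\psi=e^{\tau\psi}\Box e^{-\tau\psi}=P_1+i\tau P_2$. The operators $P_1,P_2$ are symmetric, with principal symbols
$$p_1=\langle\eta,\eta\rangle-\tau^2\langle\psi',\psi'\rangle,\qquad p_2=2\langle\psi',\eta\rangle .$$
Their bracket is $\{p_1,p_2\}=4(\psi''[J\eta]+\tau^2\psi''[J\psi'])$. By hypothesis it is positive over $y$ where $p_1=p_2=0$ and $(\eta,\tau)\ne0$. Put $\Lambda=(\tau^2+|\eta|^2)^{1/2}$. By homogeneity and compactness, for large $\mu$ we have
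$$\mu\Lambda^{-2}p_1^2+\mu p_2^2+\{p_1,p_2\}\gtrsim\Lambda^2\quad\text{near }y.$$
Let $\Lambda$ also denote the Fourier multiplier. For smooth $v$ supported near $y$ and large $\tau$, Gårding's inequality gives
$$\|P_\psi v\|^2\ge\tau\big(\mu\|\Lambda^{-1}P_1v\|^2+\mu\|P_2v\|^2+(i[P_1,P_2]v,v)\big)\gtrsim\tau\|\Lambda v\|^2 .$$

Apply this to $\chi\Lambda^{-1}v$, where the cutoff $\chi$ equals one near a smaller closed ball containing $\operatorname{supp}v$. The commutator $[P_\psi,\chi\Lambda^{-1}]$ is uniformly bounded on $L^2$, and $\|\Lambda(1-\chi)\Lambda^{-1}v\|\lesssim\tau^{-1}\|v\|$. Hence $\tau^{1/2}\|v\|\lesssim\|\Lambda^{-1}P_\psi v\|$. This proves the claim for smooth $w$, and the general case follows by mollification. ∎

Suppose that $V_k$ is bounded in $L^\infty(Q_0)$, that $\tau_k\to\infty$, and that

$$
\|u_k\|_{L^2(Q_0)}\le1,\qquad\|(\Box+V_k)u_k\|_{H^{-1}(Q_0)}\le e^{-\tau_k}. \tag{3}
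$$

Pass to a subsequence along which $\ell(D)=-\lim\tau_k^{-1}\log\|u_k\|_{L^2(D)}\in[0,\infty]$ exists for every open ball $D\subset Q_0$ with rational center and radius. Define the *decay rate*
$$a(y)=\min\Big(1,\ \sup_{D\ni y}\ell(D)\Big).$$
It is lower semicontinuous. Let $\psi$ be continuous, let $L\subset Q_0$ be compact, and let $D$ be a neighborhood of a point $y$ with $a(y)<1$. Covering by small balls gives

$$
\|e^{\tau_k\psi}u_k\|_{L^2(L)}\le e^{\tau_k(\max_L(\psi-a)+o(1))},\qquad
\|e^{\tau_k\psi}u_k\|_{L^2(D)}\ge e^{\tau_k(\psi(y)-a(y)-o(1))}. \tag{4}
$$

**Lemma 2.** *Let $\psi$ be smooth. If $a-\psi$ has a local minimum at $y$, with $a(y)<1$ and $\psi'(y)\ne0$, then $\mathcal H(\psi'(y),\psi''(y))\le0$.*

*Proof.* Suppose not. After adding a constant and subtracting $|\cdot-y|^4$, we may assume that $\psi(y)=a(y)$ and that $\psi<a$ at the other points of a small closed ball about $y$. In particular $\max\psi<1$ on the ball. Let $\chi$ be supported in the ball and equal to one near $y$. Lemma 1 absorbs the potential and gives
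$$\|e^{\tau_k\psi}\chi u_k\|_{L^2}\lesssim\tau_k\big(e^{\tau_k(\max\psi-1)}+\|e^{\tau_k\psi}u_k\|_{L^2(\operatorname{supp}\chi')}\big).$$
By (4), the right side is exponentially small and the left side is not. ∎

### 2.2. A comparison lemma

The next lemma shows that an admissible function can exceed a strict supersolution only if the largest excess is unchanged by small translations. This alternative follows an idea of Barles and Busca [3]. The additional difficulties here are the discontinuity of $\mathcal H$ on the light cone and the absence of strictness when $s=0$.

**Lemma 3.** *Let $b$ be admissible, with support $K$ and exceptional set $E$, and let $r,\kappa>0$. Let $a:(K\cup E)^{3r}\to[0,1]$ be lower semicontinuous, with $a=1$ on $E^{3r}$. Assume that*

$$
\mathcal H(\psi',\psi''+\kappa\,\psi'\otimes\psi')\le0 \tag{5}
$$

*for smooth $\psi$, at every local minimum of $a-\psi$ where $a<1$ and $\psi'\neq0$. Put*
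$$\mu(\rho)=\max\{b(x)-a(y):x\in K,\ |x-y|\le\rho\}.$$
*If $\mu(0)>0$, then $\mu(r)=\mu(0)$.*

*Proof.* Suppose that $\mu(r)>\mu(0)$.

*Step 1: doubling the variables.* Choose a smooth $h$ with $h'>0$, $h(0)=0$, $h(r^2)<\mu(r)-\mu(0)$ and $h(4r^2)>1$. The function
$$\Psi(x,y)=b(x)-a(y)-h(|x-y|^2),\qquad x\in K,\quad|x-y|\le2r,$$
has a maximum larger than $\mu(0)$. On the compact set where $\Psi\ge(\max\Psi+\mu(0))/2$ we have $0<|x-y|<2r$, $b(x)>0$ and $a(y)<1$. Consequently $x\notin E$ there.

Let $\chi:\mathbb R^n\setminus0\to[0,1]$ be smooth, with $\chi(z)=1$ for $z^0\ge|z|/4$ and $\chi(z)=0$ for $z^0\le-|z|/4$. Put
$$w(t,z)=\chi(z)e^{\lambda t}+(1-\chi(z))e^{-\lambda t},\qquad\Theta(x,y)=h(|x-y|^2)-\varepsilon w(y^0,x-y).$$
We fix a large $\lambda$ and let $\varepsilon\to0$. The constants $c,C$ below are independent of both parameters once $\varepsilon$ is small in terms of $\lambda$.

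For small $\varepsilon$, the function $b(x)-a(y)-\Theta(x,y)$ attains its maximum at a point $(x,y)$ of the compact set above. Since $b=0$ outside $K$, this is a local maximum in $\mathbb R^{2n}$. At this point put $z=x-y$, $p=\Theta_x$ and $q=-\Theta_y$. Then
$$q=2h'(|z|^2)z+O_\lambda(\varepsilon),\qquad c\le|q|\le C,$$
and
$$p=q-\sigma e_0,\qquad\sigma=\varepsilon\,\partial_tw,\qquad|\sigma|\le\varepsilon\lambda w .$$

The theorem on sums [7, Theorem 3.2] provides symmetric matrices $A_1,A_2$ such that $(p,A_1)$ is in the closed second order superjet of $b$ at $x$, $(q,A_2)$ is in the closed subjet of $a$ at $y$, and
$$-(1+\|\Theta''\|)\,\mathrm{Id}\le\operatorname{diag}(A_1,-A_2)\le\Theta''+(\Theta'')^2 .$$
Thus $\|A_1\|,\|A_2\|\le C$. The Hessian of $h(|x-y|^2)$ annihilates the vectors $(\eta,\eta)$, so

$$
A_1[\eta]-A_2[\eta]\le-\varepsilon\lambda^2w\,(\eta^0)^2+O_\lambda(\varepsilon^2)|\eta|^2,\qquad\eta\in\mathbb R^n. \tag{6}
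$$

By (5) and the lower semicontinuity of $\mathcal H$, there is $(\xi,s)\in\mathcal C(q)$ with

$$
A_2[\xi]+s^2A_2[Jq]+\kappa s^2\langle q,q\rangle^2\le0. \tag{7}
$$

In particular $q$ is not timelike.

*Step 2: passing from $q$ to $p$.* We claim that $p$ is spacelike and that there are $\tilde\xi,\eta$ with $p\cdot\tilde\xi=p\cdot\eta=0$ and
$$|\tilde\xi-\xi|\le C|\sigma|,\qquad|\eta|\le C,\qquad\langle\eta,\eta\rangle=\pm1,\qquad e\,\langle\eta,\eta\rangle\le0,$$
where $e=\langle\tilde\xi,\tilde\xi\rangle-s^2\langle p,p\rangle$. Note that then $|e|\le C|\sigma|$.

If $|q^0|<|q|/2$, then $p$ lies in a fixed compact set of spacelike vectors. Let $\tilde\xi$ be the Euclidean projection of $\xi$ onto $p^\perp$. This hyperplane is uniformly Lorentzian, so $\eta$ can be chosen with either sign.

If $|q^0|\ge|q|/2$, the choice of $\chi$ ensures that $\sigma$ is nonzero and has the sign of $q^0$. Hence $0<|p^0|<|q^0|$, and $p$ is spacelike. Obtain $\tilde\xi$ from $\xi$ by multiplying its time component by $q^0/p^0$. Then $p\cdot\tilde\xi=0$ and $e\le0$. Since $d\ge2$, we can take for $\eta$ a purely spatial unit vector orthogonal to $p$. This proves the claim.

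The quadratic polynomial $\rho\mapsto\langle\tilde\xi+\rho\eta,\tilde\xi+\rho\eta\rangle-s^2\langle p,p\rangle$ now has roots $\rho_-\le0\le\rho_+$ with $\rho_-\rho_+=-|e|$. By (A2) and continuity, $\mathcal H(p,A_1)\ge0$. Therefore
$$R(\rho)=A_1[\tilde\xi+\rho\eta]+s^2A_1[Jp]$$
is nonnegative at both roots. The function $R(\rho)-A_1[\eta](\rho-\rho_-)(\rho-\rho_+)$ is affine, so it is nonnegative at $0$. Thus $R(0)\ge-C|e|$, which gives

$$
A_1[\xi]+s^2A_1[Jq]\ge-C\varepsilon\lambda w. \tag{8}
$$

*Step 3: the contradiction.* Apply (6) to $\xi$ and to $sJq$, and use (7) and (8). We find
$$\kappa s^2\langle q,q\rangle^2+\varepsilon\lambda^2w\big((\xi^0)^2+s^2(q^0)^2\big)\le C\varepsilon\lambda w+O_\lambda(\varepsilon^2).$$
The first term shows that $s^2\langle q,q\rangle\to0$ as $\varepsilon\to0$. Hence
$$2\big((\xi^0)^2+s^2(q^0)^2\big)=|\xi|^2+s^2|q|^2-2s^2\langle q,q\rangle\ge c .$$
For fixed $\lambda$, the function $w$ is bounded below by a positive constant. Dividing by $\varepsilon w$ and letting $\varepsilon\to0$ gives $c\lambda^2\le C\lambda$, which is false for large $\lambda$. ∎

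### 2.3. Waves on a plateau

The first step of the next proof shows that energy cannot accumulate just outside a plateau. The other two steps are the compactness and uniqueness argument of [2].

**Lemma 4.** *Let $B$ be a nonempty compact set, let $r>0$, and let $F$ be a relatively closed subset of $O=B^r$. Assume the following.*

- **(P1)** *If a smooth function $\rho$, restricted to $B$, has a local minimum at $x\in B\cap F^r$, then $\rho'(x)$ is not spacelike.*
- **(P2)** *No connected component of the intersection of $O$ with a null line is contained in $F$.*

*Let $V_0$ be bounded on $O$, and either analytic or smooth with $\partial_tV_0=0$. Let $V_k\to V_0$ in $L^\infty(O)$. Suppose that $v_k\in L^2_{\rm loc}(O)$ is bounded in $L^2(B^{r/2})$ and that*
$$(\Box+V_k)v_k\to0\ \text{ in }H^{-1}_{\rm loc}(O),\qquad v_k\to0\ \text{ in }L^2_{\rm loc}(O\setminus F).$$
*Then $v_k\to0$ in $L^2_{\rm loc}(O)$.*

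*Proof.* *Step 1: boundedness.* Let $F_1$ be the set of points of $O$ having no neighborhood on which $v_k$ is bounded in $L^2$. It is relatively closed and contained in $F$. Suppose that it is not empty, and choose $r_1$ with $r/2\le\operatorname{dist}(B,F_1)<r_1<r$. Minimize
$$\Theta(x,y)=|x-y|^2-\varepsilon y^0(x^0-y^0)$$
over the compact set of $(x,y)\in B\times F_1$ with $|x-y|\le r_1$. For small $\varepsilon>0$, the difference $z=x-y$ at a minimizer satisfies $r/2\le|z|<r_1$. There,
$$p=\Theta_x=2z+O(\varepsilon),\qquad-\Theta_y=p+\varepsilon z^0e_0 .$$
By (P1), $p$ is not spacelike. So $|p^0|\ge|p|/\sqrt2$, and $z^0$ has the sign of $p^0$. It follows that $\Theta_y$ is timelike. Hence, near $y$, one of the two closed solid light cones with vertex $y$ meets $F_1$ only at $y$. By symmetry we may suppose that it is the past cone $\Gamma$.

Let $\chi$ be supported close to $y$ and equal to one near $y$. Choose $\chi_1\in C_0^\infty(O\setminus F_1)$ equal to one near $\Gamma\cap\operatorname{supp}\chi'$, and extend $V_k$ by zero. By finite speed of propagation, $\chi v_k$ coincides on a fixed neighborhood of $y$ with the retarded solution of
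$$(\Box+V_k)w_k=\chi(\Box+V_k)v_k+\chi_1[\Box,\chi]v_k .$$
The right side is bounded in $H^{-1}$ and supported in a fixed compact set. The retarded inverse of $\Box$ maps $L^2_{\rm comp}$ to $H^1_{\rm loc}$ and commutes with derivatives, so it maps $H^{-1}_{\rm comp}$ to $L^2_{\rm loc}$. By the energy estimate, the same holds uniformly for $\Box+V_k$. Thus $v_k$ is bounded near $y$, a contradiction.

*Step 2: compactness.* Let $v$ be the weak limit of a subsequence. Then $\Box(v_k-v)\to0$ in $H^{-1}_{\rm loc}(O)$, by Rellich's theorem. Consequently any microlocal defect measure of $v_k-v$ is carried by the characteristic set and is invariant under the bicharacteristic flow in $O$ [10, 18]. Its support lies over $F$, so it is zero by (P2). The subsequence therefore converges in $L^2_{\rm loc}(O)$. Its limit belongs to
$$\mathcal K=\{v\in L^2_{\rm loc}(O):(\Box+V_0)v=0,\ \operatorname{supp}v\subset F\}.$$

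*Step 3: $\mathcal K=\{0\}$.* By (P2), each component of $O$ meets the open set $O\setminus F$.

If $V_0$ is analytic, the analytic wave front set of $v\in\mathcal K$ is a union of maximal null bicharacteristics over $O$ [12]. It lies over $F$, so it is empty. Hence $v$ is analytic, and so $v=0$.

Now let $V_0$ be smooth and independent of time. The same argument with the smooth wave front set [13, Theorem 26.1.1] shows that $\mathcal K\subset C^\infty(O)$. Thus $\partial_t$ acts on $\mathcal K$. Steps 1 and 2, applied to sequences in $\mathcal K$, show that $\|\cdot\|_{L^2(B^{r/2})}$ is a norm on $\mathcal K$ with compact unit ball. So $\mathcal K$ has finite dimension. If it were nontrivial, it would contain $v\ne0$ with $\partial_tv=\nu v$ for some $\nu\in\mathbb C$. Then $(\partial_t^2+\Delta)v=(2\nu^2+V_0)v$, and elliptic unique continuation gives $v=0$. ∎

### 2.4. Conditional Hölder stability

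**Theorem 5.** *Let $V_0$ be analytic in $Q$, or smooth with $\partial_tV_0=0$. Let $x_*\in Q$ and $0<\theta<\alpha(x_*)$. Then there are $U\ni x_*$, $W_0$, $Q_0$ and $C,\varepsilon>0$ such that (1) holds for all $V$ with $\|V-V_0\|_{L^\infty(Q_0)}\le\varepsilon$.*

*Proof.* Choose an admissible $b$ with $b(x_*)>\theta$. Let $K$ be its support and $E$ its exceptional set. Take $r$ so small that $W_0=E^{3r}\Subset W$ and $Q_0=(K\cup E)^{3r}\Subset Q$.

Suppose that the theorem fails, and let $U_k$ be the ball of radius $1/k$ about $x_*$. Then there are $V_k\to V_0$ in $L^\infty(Q_0)$ and functions $u_k$ of unit norm in $L^2(Q_0)$ that violate (1) with $U=U_k$ and $C=k$. Define $\tau_k$ by $\|u_k\|_{L^2(U_k)}=ke^{-\theta\tau_k}$. Then $\tau_k\to\infty$, (3) holds, and $\|u_k\|_{L^2(W_0)}\le e^{-\tau_k}$. The decay rate $a$ of a subsequence therefore satisfies
$$a=1\ \text{ on }W_0,\qquad a(x_*)\le\theta .$$

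Let $f(s)=s+\delta s(1-s)$, with $\delta\in(0,1)$ so small that $f(\theta)<b(x_*)$. Its inverse $g$ satisfies $g'>0$ and $g''\ge\kappa g'$ on $[0,1]$ for some $\kappa>0$. If $\psi$ touches $f(a)$ from below, then $g(\psi)$ touches $a$ from below. By Lemma 2, $f(a)$ satisfies (5). Lemma 3 applies to $b$ and $f(a)$, and gives a point $x_0\in K$ such that

$$
b(x)-f(a(y))\le b(x_0)-f(a(x_0))\qquad\text{for }x\in K,\ |x-y|\le r. \tag{9}
$$

The right side is positive, so $b_0=b(x_0)>0$ and $a_0=a(x_0)<1$. Put
$$B=\{b\ge b_0\},\qquad F=\{y\in B^r:a(y)\le a_0\}.$$
Then $F^r$ is disjoint from $E$, and (9) gives $b\le b_0$ on $F^r$. We check the hypotheses of Lemma 4.

Suppose that (P1) fails for $\rho$ at $x$. We may assume that $\rho(x)=0$ and that the minimum is strict. Since $\mathcal C(\rho'(x))$ contains a pair with $s\ne0$, the function $\psi=\rho-\lambda\rho^2$ has $\mathcal H(\psi',\psi'')<0$ at $x$ for large $\lambda$. Choose a small closed ball $D\subset F^r$ about $x$ on which this inequality persists and $\psi'$ is spacelike, and such that $\psi>0$ on $B\cap\partial D$. On the compact set $\partial D\cap\{\psi\le0\}$, the maximum of $b$ is less than $b_0$. So for small $\varepsilon>0$, the function $b-\varepsilon\psi$ is less than $b_0$ on $\partial D$ and equals $b_0$ at $x$. It has an interior maximum, contrary to (A2).

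Suppose that (P2) fails for a component $I$. Pick $y\in I$ and $x\in B$ with $|x-y|<r$. The endpoints of $I$ have distance $r$ from $B$. Hence the null segment $\overline I+(x-y)$ meets $B$ and has both endpoints outside $B$. It lies in $F^r$, so it avoids $E$. This contradicts (A1).

Finally let $v_k=u_k/\|u_k\|_{L^2(B^{r/2})}$. By (4), the denominator is at least $e^{-\tau_k(a_0+o(1))}$. Since $a_0<1$, and $a>a_0$ on $B^r\setminus F$, both convergence hypotheses of Lemma 4 hold. Thus $v_k\to0$ in $L^2(B^{r/2})$, contradicting the normalization. ∎

## 3. Instability results

Throughout this section $K\subset Q$ and $E\subset W\cap K$ are compact, $V_0\in C_0^\infty(\mathbb R^n;\mathbb R)$, and $P=\Box+V_0$. We first describe the decay rates that can be assembled from beams and wave packets. We then realize them by exact solutions.

### 3.1. Blocks and profiles

A *block* is a pair $(D,\varphi)$. Here $D$ is a compact convex set with nonempty interior, and $\varphi$ is smooth near $D$, positive on $D$, and at least $1$ on $D\cap E$. We also require one of the following conditions.

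- **(I)** On $D$, the gradient $\varphi'$ is spacelike and $\mathcal H(\varphi',\varphi'')<0$.
- **(II)** The function $\varphi$ is smooth on $\mathbb R^n$ and $\xi\cdot\varphi'\equiv0$ for a fixed null vector $\xi$.

A *configuration* is a finite family of blocks $(D_j,\varphi_j)$ whose interiors cover $K$, such that each $x\in K\cap\partial D_j$ lies in the interior of some $D_l$ with $\varphi_l(x)<\varphi_j(x)$. Its *profile* is
$$\Phi(x)=\min\{\varphi_j(x):x\in D_j\}.$$
The minimum is attained only by blocks containing $x$ in their interior, so $\Phi$ is continuous on $K$. The constant $1$ on a large ball is a configuration, and finite unions of configurations are configurations.

Let $\beta$ be the infimum of all profiles on $K$, extended by zero outside $K$.

**Lemma 6.** *The function $\beta$ is admissible. In particular, $\beta\le\alpha$.*

*Proof.* It is upper semicontinuous, takes values in $[0,1]$, and is supported in $K$. If a block $(D,\varphi)$ satisfies $\varphi>\beta$ on $K\cap\partial D$, then

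$$
\beta\le\varphi\quad\text{on }D. \tag{10}
$$

Indeed, by compactness a single configuration has profile less than $\varphi$ on $K\cap\partial D$, and the block can be added to it.

To prove (A1), take a null segment disjoint from $E$, contained in a line $L$. Let $c$ exceed the values of $\beta$ at both ends. Let $D$ be the solid cylinder of radius $\delta$ with the segment as axis, and put $\varphi=c+\delta^{-2}\operatorname{dist}(\cdot,L)^2$. For small $\delta$ this is a block of type (II), and $\varphi>\beta$ on $\partial D$. By (10), $\beta\le c$ on the segment.

Suppose that (A2) fails for $\psi$ at $x$, and normalize $\psi(x)=\beta(x)$. Since $\psi\ge0$ near $x$ and $\psi'(x)\ne0$, we have $\psi(x)>0$. For small $\delta$ and $\rho$, the function $\psi+\delta(|\cdot-x|^2-\rho^2/2)$ on the closed ball of radius $\rho$ about $x$ is a block of type (I). It exceeds $\beta$ on the boundary and is less than $\beta$ at the center, contrary to (10). ∎

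### 3.2. Approximate solutions

Put $N=n+2$. The *Cauchy jet* of a function at a point is the list of its derivatives of order at most $N$ that contain at most one time derivative.

Let $\zeta\in\mathbb C^n\setminus0$ satisfy $\langle\zeta,\zeta\rangle=0$, with the form extended bilinearly. Define
$$Z=-2i\,J\zeta\cdot\partial,\qquad\sigma(z)=\frac{z\cdot J\bar\zeta}{|\zeta|^2},\qquad\Pi z=z-\sigma(z)J\zeta,$$
$$Ig(z)=\frac i2\,\sigma(z)\int_0^1g\big(\Pi z+s\sigma(z)J\zeta\big)\,ds .$$
Then $ZI=\mathrm{Id}$ on polynomials, and on all smooth functions if $\zeta$ is real. We have $P(e^{i\lambda\zeta\cdot y}g)=e^{i\lambda\zeta\cdot y}(\lambda Z+P)g$. So if $Zg_0=0$ and $g_k=(-\lambda^{-1}IP)^kg_0$, then

$$
P\Big(e^{i\lambda\zeta\cdot y}\sum_{k=0}^Mg_k\Big)=e^{i\lambda\zeta\cdot y}Pg_M. \tag{11}
$$

The operator $I\Box$ lowers the degree of a polynomial. Hence for each multi-index $\nu$, the finite sum
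$$e_{\zeta,\nu}(z)=e^{i\zeta\cdot z}\sum_{k\ge0}(-I\Box)^k(\Pi z)^\nu$$
solves the free wave equation. It depends continuously on $\zeta$.

**Lemma 7.** *The Cauchy jets at $0$ of the functions $e_{\zeta,\nu}$ span the space of all Cauchy jets. If $\zeta$ ranges over a compact set, a fixed finite set of indices $\nu$ suffices, with uniformly bounded coefficients.*

*Proof.* Suppose that $g$ is a polynomial and $\Box(e^{i\zeta\cdot z}g)=0$. Then $q=g+I\Box g$ satisfies $Zq=0$, so $q=q\circ\Pi$. Also $g=\sum_k(-I\Box)^kq$. Thus the $e_{\zeta,\nu}$ span all solutions of this form.

If their Cauchy jets did not span, there would be a nonzero polynomial $R(\eta)$, of degree at most one in $\eta^0$, such that $R(-i\partial)v(0)=0$ for all these solutions $v$. Parametrize the complex null cone holomorphically near $\zeta$ by $\eta(w)$, with $\eta(0)=\zeta$. All $w$-derivatives of $e^{i\eta(w)\cdot z}$ at $w=0$ are solutions of the above form. Therefore $R(\eta(w))\equiv0$. Since $n\ge3$, the polynomial $\langle\eta,\eta\rangle$ is irreducible, and so it divides $R$. This contradicts the degree of $R$ in $\eta^0$.

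The last assertion follows from continuity and compactness. ∎

**Lemma 8.** *Let $(D,\varphi)$ be a block. Put $\lambda=\tau$ for type (I) and $\lambda=\tau^3$ for type (II). There are vectors $\zeta(x)$, $x\in D$, in a compact subset of the punctured complex null cone, and for each $\nu$ smooth functions $v=v_{x,\nu,\tau}$, such that for large $\tau$ and every $\gamma$*

$$
|\partial^\gamma v|\le C_\gamma\tau^{A_\gamma}e^{-\tau\varphi},\qquad|\partial^\gamma Pv|=O(\tau^{-\infty})e^{-\tau\varphi}\qquad\text{on }D, \tag{12}
$$

$$
e^{\tau\varphi(x)}v(x+z/\lambda)-e_{\zeta(x),\nu}(z)\to0\qquad\text{in }C^{N+1}(\{|z|\le1\}). \tag{13}
$$

*Both statements are uniform in $x\in D$.*

*Proof.* We use the coordinate $y$ centered at $x$, and first fix the number $M\ge|\nu|$ in (11).

*Type (II).* Take $\zeta=J\xi$ and $g_0=(\lambda\Pi y)^\nu e^{-\tau\varphi(x+y)}$. The exponential is annihilated by $Z$ and commutes with $I$. Each application of $P$ costs at most a factor $\tau^2$. Hence $g_k=O(\lambda^{|\nu|}\tau^{-k})e^{-\tau\varphi}$, and each derivative costs a further factor $\tau$. Let $v=e^{i\lambda\zeta\cdot y}\sum_{k\le M}g_k$.

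*Type (I).* We use Hörmander's wave packets; compare [13, Section 28.2]. Let $p=\varphi'(x)$ and $A=\varphi''(x)$. Since the pairs with $s\neq0$ are dense in $\mathcal C(p)$, there is $\xi$ with
$$p\cdot\xi=0,\qquad\langle\xi,\xi\rangle=\langle p,p\rangle,\qquad A[\xi]+A[Jp]<0 .$$
Then $\zeta=J\xi+ip$ is null. Write $y=y_1\xi+y_2Jp+y''$, with $y''$ in a complementary subspace, and put $w=y_1+iy_2$. On the plane $y''=0$ we have $A[y]=\operatorname{Im}(\mu w^2)-c|w|^2$ for some $\mu\in\mathbb C$ and $c>0$. For large $C$, the quadratic form $S(y)=\mu w^2+iC|y''|^2$ satisfies
$$ZS=0,\qquad\operatorname{Im}S(y)-A[y]\gtrsim|y|^2 .$$
These choices can be made continuously near each $x$, and hence with uniform bounds on $D$. Put $G=e^{-\tau\varphi(x)+i\tau S(y)/2}$. On a fixed small ball,

$$
|e^{i\tau\zeta\cdot y}G(y)|\le e^{-\tau\varphi(x+y)-c\tau|y|^2}. \tag{14}
$$

Take $g_0=(\tau\Pi y)^\nu G$. In (11), replace $V_0$ by its Taylor polynomial of degree $M$ at $x$, and interpret $I(Gg)$ as $G\,Ig$ for polynomials $g$. This is legitimate because $ZG=0$.

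In the variable $Y=\tau^{1/2}y$, the operator $\tau^{-1}IP$ carries a factor $\tau^{-1/2}$. So $g_k$ is $\tau^{(|\nu|-k)/2}G$ times a polynomial in $Y$ with bounded coefficients. Let $v$ be $e^{i\tau\zeta\cdot y}\sum_{k\le M}g_k$ times a fixed cutoff that equals one near $0$ and is supported where (14) holds. The Gaussian in (14) absorbs the polynomials. It makes the Taylor remainder gain a factor $\tau^{-(M+1)/2}$, and it makes the cutoff error exponentially small relative to $e^{-\tau\varphi}$.

*Both types.* We have obtained (12) with $O(\tau^{A_\gamma-M/2})$ in place of $O(\tau^{-\infty})$, where $A_\gamma$ is independent of $M$. In the variable $z=\lambda y$, the operator $\lambda^{-1}IP$ becomes $I(\Box+\lambda^{-2}V_0)$. The envelopes $e^{-\tau\varphi}$ and $G$, multiplied by $e^{\tau\varphi(x)}$, tend to $1$ with all derivatives. This gives (13). To finish, let $M=M(\tau)$ tend to infinity sufficiently slowly, and increase each $A_\gamma$ by one. ∎

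### 3.3. From approximate to exact solutions

Fix a configuration. Its defining conditions persist on a compact neighborhood $K_1$ of $K$. Choose $\chi_j\in C_0^\infty(\operatorname{int}D_j;[0,1])$ equal to one near the compact set $\{x\in K_1\cap D_j:\varphi_j(x)=\Phi(x)\}$, and put
$$m=\sum_j\chi_je^{-\tau\varphi_j}.$$
On $K_1$, the weight $m$ is comparable to $e^{-\tau\Phi}$, and $|\partial^\gamma m|\lesssim\tau^{|\gamma|}m$.

We call a $\tau$-dependent function *moderate* if each of its derivatives is $O(\tau^Am)$ on $K_1$ for some $A$. We call it *negligible* if each of its derivatives is $O(\tau^{-\infty}m)$ there.

**Lemma 9.** *There is $A$ such that for large $\tau$ there are at most $\tau^A$ real functions $v_i$, uniformly moderate and with $Pv_i$ uniformly negligible, having the following property. For each $x\in K$, each real null vector $\ell$ of Euclidean length one and each $0\le k\le N$, there is a real vector $c$ with $|c|\le\tau^A$ and*

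$$
\sum_ic_iv_i(x+y)=m(x)(\ell\cdot y)^k+O(|y|^{k+1}). \tag{15}
$$

*Proof.* For each block take the real and imaginary parts of $\chi_jv_{x',\nu,\tau}$. Here $x'$ runs through a $\tau^{-4}$-net of $D_j$, and $\nu$ through the finite set of Lemma 7. On $K_1\cap\operatorname{supp}\chi_j'$ we have $\varphi_j\ge\Phi+\delta$ for some $\delta>0$. By (12), these functions are moderate and their images under $P$ are negligible.

Let $\varepsilon_\tau=O(\tau^{-\infty})$ be a positive bound for $|\partial^\gamma Pv|/m$ on $K_1$, over all these functions $v$ and all $|\gamma|\le N$. Add to the family the negligible functions $\varepsilon_\tau m(x)x^\gamma$ with $|\gamma|\le N$.

Given $x\in K$, choose $j$ with $\varphi_j(x)=\Phi(x)$ and a net point $x'$ within $\tau^{-4}$ of $x$. Then $\chi_j=1$ near $x$, and $\lambda|x-x'|\le\tau^{-1}$. By Lemma 7 and (13), a real combination $v$ with bounded coefficients has the same Cauchy jet at $x$ as $h=m(x)(\ell\cdot(\,\cdot-x))^k$.

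Since $\Box h=0$, the difference $g=v-h$ satisfies
$$\partial_t^2g=\Delta g-V_0g-V_0h+Pv .$$
The function $h$ vanishes to order $k$ at $x$. Induction on the number of time derivatives therefore gives $\partial^\gamma g(x)=O(\varepsilon_\tau m(x))$ for $|\gamma|\le k$. This discrepancy is removed by the added functions, with coefficients $O(\tau^N)$. ∎

We would like to divide $Pu$ by $u$ for a combination $u$ of the $v_i$, but $u$ has zeros. The next lemma arranges that the vector field
$$Xf=\langle u',f'\rangle$$
is tangent to the zero set to finite order at most.

**Lemma 10.** *There is $A$ such that for large $\tau$ there is a real moderate function $u$, with $Pu$ negligible, satisfying*

$$
|u|+|u'|\ge\tau^{-A}m,\qquad\sum_{k=0}^Nm^{-2k-2}(X^ku)^2\ge\tau^{-A}\qquad\text{on }K. \tag{16}
$$

*Proof.* Let $u=\sum c_iv_i$ with independent standard Gaussian coefficients. With probability tending to one, all $|c_i|\le\tau$. On this event $u$ is moderate and $Pu$ is negligible. Moreover, the functions $(u,u')/m$ and $X^ku/m^{k+1}$, $k\le N$, are $\Lambda$-Lipschitz on $K$, where $\Lambda$ is a fixed power of $\tau$. We take $\Lambda$ larger than the bound on $|c|$ in Lemma 9.

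We use the following fact. Condition a standard Gaussian vector on linear functionals that annihilate a vector $c^*$. Then the conditional standard deviation of a linear functional $\mathcal L$ is at least $|\mathcal L(c^*)|/|c^*|$.

Null vectors span $\mathbb R^n$. So (15), with $k=0,1$, shows that the random vector $(u,u')(x)/m(x)\in\mathbb R^{n+1}$ has density $O(\Lambda^{n+1})$. Take an $s$-net of $K$ with $O(s^{-n})$ points. The probability that this vector has length at most $2\Lambda s$ at some net point is $O(\Lambda^{2n+2}s)$. Choose $s=\Lambda^{-2n-3}$ and $\eta=\Lambda s$. With probability tending to one, $|(u,u')|\ge\eta m$ throughout $K$.

For $k\ge2$, induction gives
$$X^ku=2u^{(k)}(Ju',\dots,Ju')+\text{a polynomial in derivatives of order less than }k,$$
where $u^{(k)}$ is the $k$-th differential. Fix $x\in K$ and condition on the derivatives of order less than $k$ at $x$. If $|u'(x)|\ge\eta m(x)/2$, there is a unit null vector $\ell$ with $|\ell\cdot Ju'(x)|\gtrsim\eta m(x)$. By (15), $X^ku(x)/m(x)^{k+1}$ is then conditionally Gaussian with standard deviation $\gtrsim\eta^k/\Lambda$.

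Apply this successively for the $n+1$ values $k=2,\dots,N$. Consider the event that some point of an $s_1$-net satisfies
$$|u'|\ge\eta m/2\quad\text{and}\quad|X^ku|\le2\Lambda s_1m^{k+1}\ \text{ for all }2\le k\le N .$$
Its probability is $O\big(s_1(\Lambda^2\eta^{-N})^{n+1}\big)$, which tends to zero if $s_1$ is a sufficiently large negative power of $\tau$. Outside the exceptional events, each net point has either $|u|\ge\eta m/2$ or $|X^ku|>2\Lambda s_1m^{k+1}$ for some $k$. The Lipschitz bounds now give (16). ∎

**Theorem 11.** *Let $V_0\in C^\infty(Q;\mathbb R)$, let $U,W_0,Q_0$ be as in (1), and let $x_*\in U$ satisfy $\alpha(x_*)<\theta<1$. Then there are $\theta_1<\theta$, real potentials $V_\tau\to V_0$ in $C^\infty(Q)$, and real smooth solutions of $(\Box+V_\tau)u_\tau=0$ in $Q_0$, such that for every $k$, as $\tau\to\infty$,*
$$\|u_\tau\|_{C^k(Q_0)}\le e^{o(\tau)},\qquad\|u_\tau\|_{C^k(W_0)}\le e^{-\tau+o(\tau)},\qquad\|u_\tau\|_{L^2(U)}\ge e^{-\theta_1\tau}.$$
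*In particular, (1) does not hold with a constant that is uniform near $V_0$.*

*Proof.* Take $E=\overline{W_0}$ and a compact set $K\subset Q$ containing $\overline{Q_0}$ in its interior. For the construction, cut off $V_0$ outside $K$. By Lemma 6, some configuration has $\Phi(x_*)<\theta$. Let $u$ be given by Lemma 10.

We remove the error by an algebraic inversion in the manner of Gromov [11, Section 2.3.8]. A correction of this kind is also used in [17]. On the interior of $K$, write
$$Pu=\sum_{k=0}^Nh_kX^ku,\qquad h_k=\frac{m^{-2k-2}X^ku}{\sum_{j=0}^Nm^{-2j-2}(X^ju)^2}\,Pu .$$
By (16), all derivatives of $h_k$ are $O(\tau^{-\infty}m^{-k})$. Define
$$g=\frac12\sum_{0\le j<k\le N}\big((-X)^jh_k\big)\,X^{k-1-j}u,\qquad w=-\sum_{k=0}^N(-X)^kh_k-\Box g+\langle g',g'\rangle .$$
Each application of $X$ contributes one factor $m$ and a power of $\tau$. So $g$ and $w$ are $O(\tau^{-\infty})$ together with all their derivatives. The sum for $Xg$ telescopes:
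$$2Xg=Pu-u\sum_{k=0}^N(-X)^kh_k .$$
Therefore
$$P(e^gu)=e^g\big(Pu-2Xg+u(\Box g-\langle g',g'\rangle)\big)=-w\,e^gu .$$
Put $u_\tau=e^gu$ and $V_\tau=V_0+\chi w$, where $\chi\in C_0^\infty(\operatorname{int}K)$ equals one on $Q_0$.

The upper bounds hold because $u$ is moderate, $\Phi>0$ on $K$, and $\Phi\ge1$ on $E$. Next use the first inequality of (16) at $x_*$ and the bound on $u''$. Taylor's formula gives, for some $A$, a ball of radius $\tau^{-A}$ in $U$ on which $|u|\ge\tau^{-A}e^{-\tau\Phi(x_*)}$. The lower bound follows for any $\theta_1\in(\Phi(x_*),\theta)$. ∎

## 4. The stability landscape

### 4.1. Generic potentials

The two preceding sections combine to give the main result.

**Theorem 12.** *Let $d\geq 2$ and let $W\subset Q\subset\mathbb R^{1+d}$ be open. There is a residual set of potentials $V\in C^\infty(Q;\mathbb R)$ such that $\alpha_V(x)=\alpha(x)$ for every $x\in Q$.*

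*Proof.* Small translates of an admissible function are admissible, so the sets $\{\alpha>\theta\}$ are open. Let $\theta\in(0,1)$ and let $L\subset\{\alpha>\theta\}$ be compact. By Theorem 5 and a finite covering, each real polynomial has a neighborhood in $C^\infty(Q;\mathbb R)$ in which $\alpha_V\ge\theta$ on $L$. Polynomials are dense, so this inequality holds on an open dense set of potentials. Intersecting over rational $\theta$ and a countable exhaustion by sets $L$ gives $\alpha_V\ge\alpha$ on a residual set.

For fixed $U,W_0,Q_0,\theta,C$, the set of potentials satisfying (1) is closed. If $U$ contains a point where $\alpha<\theta$, this set has empty interior by Theorem 11. Let $U$ run through rational balls, $W_0$ and $Q_0$ through exhaustions of $W$ and $Q$, $\theta$ through the rationals, and $C$ through the integers. Outside the resulting countable union of nowhere dense sets, $\alpha_V\le\alpha$ everywhere. ∎

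**Remark 1.** Formula (2) contains the geometric control condition. Let $L\subset\mathbb R^d$ be compact, with $S=[-T,T]\times L\subset Q$. Suppose that a compact set $E\subset W$ contains $[-T,T]\times\partial L$ and meets every null segment crossing $S$ from bottom to top. Then the indicator function of $S$ satisfies (A1). It also satisfies (A2), because outside $E$ a test function has zero spatial gradient at the contact point. Thus $\alpha=1$ on $S$, with no pseudoconvexity assumption.

**Remark 2.** Genericity cannot be omitted. Let $d=3$ and $Q=\mathbb R^4$, and let $W$ be a thin neighborhood of $\{t=-1,\ |\mathbf x|=1\}$. Huygens' principle gives $\alpha_0(0)=1$. On the other hand, the null lines with direction $(1,-e_1)$ through the points $\pm\frac12(1,e_1)$ miss $W$. By (A1), every admissible function vanishes at these two points, and then on the null segment joining them. Hence $\alpha(0)=0$.

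### 4.2. The half ball

We return to the geometry of [6]. Let $0<r<R$ and
$$\Omega=\{|\mathbf x|<R,\ x^1<0\},\qquad Q=(-T,T)\times\Omega,\qquad W=Q\cap\{|\mathbf x|>r\}.$$
For $\mathbf x\in\Omega$ with $|\mathbf x|<r$, put
$$\vartheta(t,\mathbf x)=\arctan\frac{2r|x^1|}{r^2+t^2-|\mathbf x|^2},\qquad\gamma=\arctan\frac{2r^2}{T^2}.$$

**Proposition 13.** *At every point of $Q$ with $|\mathbf x|<r$,*
$$\frac{\vartheta(t,\mathbf x)-\gamma}{\pi/2-\gamma}\le\alpha(t,\mathbf x)\le\alpha_0(t,\mathbf x)\le\frac2\pi\,\vartheta(0,\mathbf x).$$
*For fixed $(t,\mathbf x)$, both $\alpha$ and $\alpha_0$ equal $\frac2\pi\vartheta(0,\mathbf x)+O(T^{-2})$ as $T\to\infty$.*

*Proof.* We have $\vartheta=\arg G$, where $G=-\langle x+ire_1,x+ire_1\rangle$. This is a Lorentzian version of one of the limiting Carleman weights in [8]. Write $\log G=\rho+i\vartheta$ and $k=-2\operatorname{Im}(1/G)$. The identities $G''=-2J$ and $\langle G',G'\rangle=-4G$ give
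$$\vartheta''=kJ-\rho'\otimes\vartheta'-\vartheta'\otimes\rho',\qquad\langle\rho',\vartheta'\rangle=k .$$
Hence, for $p=\vartheta'$ and $(\xi,s)\in\mathcal C(p)$,
$$\vartheta''[\xi]+s^2\vartheta''[Jp]=k\big(\langle\xi,\xi\rangle-s^2\langle p,p\rangle\big)=0 .$$
Moreover, $G$ is affine along null lines, so $\vartheta$ is monotone along them.

For small $\delta>0$, let
$$L=\{|t|\le T-\delta,\ |\mathbf x|\le r+\delta,\ x^1\le-\delta\},\qquad E=L\cap\{|\mathbf x|=r+\delta\}.$$
Define $\vartheta_\delta$ and $\gamma_\delta$ by replacing $x,r,T$ with $x+\delta e_1,\ r+2\delta,\ T-\delta$. Then $0\le\vartheta_\delta<\pi/2$ on $L$, and $\vartheta_\delta<\gamma_\delta$ on $\partial L\setminus E$. By the preceding paragraph, the function equal to $(\vartheta_\delta-\gamma_\delta)_+/(\pi/2-\gamma_\delta)$ on $L$ and to zero elsewhere is admissible. Letting $\delta\to0$ proves the first inequality. The second is Theorem 5.

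For the third, put $\mathbf y=\mathbf x-re_2$ and $\zeta=r(e_2+ie_1)$, so that $\zeta\cdot\zeta=0$. The function
$$\mu=\frac{G(0,\mathbf x)}{|\mathbf y|^2}=-1-\frac{2\zeta\cdot\mathbf y}{|\mathbf y|^2}$$
maps $\Omega$ into the upper half plane. Holomorphic functions of $\zeta\cdot\mathbf y$ are harmonic. By the Kelvin transform, $u_\tau=|\mathbf y|^{2-d}\mu^{i\tau}$ is therefore a time-independent solution of $\Box u_\tau=0$. Its modulus is $|\mathbf y|^{2-d}e^{-\tau\arg G(0,\mathbf x)}$. The argument is positive in $\Omega$ and exceeds $\pi/2$ where $|\mathbf x|>r$. Inserting $u_\tau$ in (1) and letting $\tau\to\infty$ gives $\theta\le\frac2\pi\vartheta(0,\mathbf x)$.

The last assertion follows by applying the lower bound to a time interval centered at $t$. ∎

**Remark 3.** For the parameters used in the experiments of [6], the target region contains points on the axis at $t=0$ with $|x^1|$ arbitrarily close to $\sqrt{0.8875}-0.5$, and $r=3/4$. Proposition 13 gives $\alpha_0<0.68$ there. This agrees with the numerical upper bound $0.85$ reported in [6].

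**Remark 4.** However large $T$ is, $\alpha$ vanishes somewhere in the open half ball at every time. Start at a point $(T,\mathbf x)$ with $\mathbf x$ in the half ball, and follow a null segment backward in time to the more distant of the two points $\pm re_2$. The segment avoids $W$ and has both ends outside $Q$, so $\alpha=0$ on it. Now repeat from its midpoint. Each step goes back in time by at least $r/2$.

If $T>2r$, every light ray through the half ball at $t=0$ meets $W$. Thus, for a generic smooth potential, observing all the rays through a point does not guarantee Hölder stability there.

### 4.3. Local finite element rates

Let $\Box u=0$, and let $u_h$ be the time-continuous lifting of the finite element approximation of [6], with Tikhonov stabilization, mesh size $h$ and polynomial degree $s$. If the data carry noise $\delta u$, put
$$\mathcal E=\|u\|_{H^{s+2}(Q)}+h^{-s}\|\delta u\|_{L^2(W)}.$$
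The analysis in [6, Section 4] gives
$$\|u-u_h\|_{L^2(W)}+\|\Box(u-u_h)\|_{H^{-1}(Q)}\lesssim h^s\mathcal E,\qquad\|u-u_h\|_{L^2(Q)}\lesssim\mathcal E .$$
Theorem 5 and a finite covering then yield
$$\|u-u_h\|_{L^2(U)}\lesssim h^{\theta s}\,\mathcal E\qquad\text{whenever }U\Subset\{\alpha>\theta\}.$$

With $h^s$ comparable to the noise level, the error near $x$ is $O(\|\delta u\|_{L^2(W)}^\theta)$ for every $\theta<\alpha(x)$. A single computation achieves these rates at all points, without knowledge of $\alpha$. By Theorem 11, no reconstruction method can achieve a larger exponent uniformly under small smooth perturbations of the equation.
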